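\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Quantitative microscopic convexity]{A Quantitative Microscopic Convexity Principle and Jerison's Harnack Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Brascamp-Lieb \cite{BL} showed that the first Dirichlet eigenfunction $u$ of a bounded convex domain is log-concave. The constant rank theorems of Caffarelli-Friedman \cite{CF} and Korevaar-Lewis \cite{KL} add that the Hessian of $-\log u$ is positive definite. A constant rank theorem is a strong maximum principle, and it gives no bound. One may ask whether a Harnack inequality stands behind it, as it does for harmonic functions.

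Let $\Omega\subset\R^n$ be a bounded convex domain, let $V\in C^\infty(\overline\Omega)$ be convex, and let $u$ be the ground state,
\begin{equation}\label{eq}
-\Delta u+Vu=\lambda u,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \max u=u(x_*)=1.
\end{equation}
Set $v=-\log u$ and $K_h=\{v\le h\}$. For $V=0$, Jerison conjectured (see \cite{J} and \cite{B1}) that on a level set of fixed height, such as $\{u\ge\frac12\}$,
\begin{equation}\label{harnack}
\sup_{K_h}v_{ee}\le C\inf_{K_h}v_{ee},\qquad\forall e\in\R^n,
\end{equation}
with a constant that depends on $n$ but not on $\Omega$. In the plane, Grieser-Jerison \cite{GJ} determined the size of the level sets. Beck \cite{B1} then obtained uniform two-sided bounds for the second derivatives on a level set of fixed height, and he showed that $u$ itself is concave there. In higher dimensions the level sets can have $n$ widely different length scales, and these need not be the length scales of $\Omega$ (see \cite{B2}).

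In this paper we disprove the conjecture for every $n\ge6$, and we prove that its lower half, the weak Harnack inequality, holds in every dimension.

By John's theorem we may choose Euclidean coordinates and numbers $L_1\le\dots\le L_n$ such that
\begin{equation}\label{john}
\{\|x\|\le1\}\subset K_1\subset\{\|x\|\le n\},\qquad\text{where }\ \|x\|^2=\sum_{i=1}^n\frac{x_i^2}{L_i^2}.
\end{equation}

\begin{theorem}\label{weak}
For every $n\ge1$ and $h>0$ there is $C=C(n,h)$, independent of $\Omega$ and $V$, such that
\[
C^{-1}\|e\|^2\le\inf_{K_h}v_{ee}\le\frac1{|K_h|}\int_{K_h}v_{ee}\,dx\le C\|e\|^2,\qquad\forall e\in\R^n.
\]
\end{theorem}

The average cannot be replaced by the supremum. Let $\kappa(\Omega)$ denote the ratio of the diameter of $\Omega$ to its inradius.

\begin{theorem}\label{counter}
Let $n\ge6$ and $V=0$. There are $c=c(n)>0$ and convex polytopes $\Omega\subset\R^n$, symmetric in each coordinate hyperplane and with $\kappa(\Omega)$ arbitrarily large, such that
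\[
v_{x_nx_n}(x_*)\ge c\,h\,\kappa(\Omega)^{\frac{n-5}{n+1}}\inf_{K_h}v_{x_nx_n},\qquad\forall\,0<h\le1.
\]
Hence there is no $h>0$ for which \eqref{harnack} holds with $C$ independent of $\Omega$.
\end{theorem}

In the other direction, Theorem \ref{weak} limits the extent of the failure.

\begin{corollary}\label{linear}
If $V=0$, then \eqref{harnack} holds with $C=C(n,h)\,\kappa(\Omega)$.
\end{corollary}

Since $\frac{n-5}{n+1}\to1$, no smaller power of $\kappa(\Omega)$ works in all dimensions. This paper does not decide whether \eqref{harnack} holds uniformly when $3\le n\le5$.

The concavity statement in Beck's planar theorem does extend to all dimensions, although the upper bound for the Hessian does not.

\begin{theorem}\label{concave}
There are $h_0,c>0$ depending only on $n$ such that $-u_{ee}\ge c\|e\|^2$ on $K_{h_0}$ for all $e\in\R^n$. In particular, $u$ is strictly concave on $\{u\ge e^{-h_0}\}$.
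\end{theorem}

Our starting point is the idea behind the microscopic convexity principle of Bian-Guan \cite{BG}. They apply the maximum principle to a quotient whose numerator and denominator both vanish where the Hessian $W$ degenerates. The quotient is regularized by passing to $W+\epsilon I$, and its concavity absorbs the third derivatives. Their quotient is $\sigma_{l+2}(W)/\sigma_{l+1}(W)$. We use a bordered determinant divided by $\det W$, and we let the border evolve by the heat flow. The resulting inequality contains no uncontrolled constant. It also has a free time parameter, which can be adjusted to each length scale $L_j$ in turn.

Other quantitative forms of log-concavity are known. Andrews-Clutterbuck \cite{AC} proved that $\nabla^2v\ge\pi^2(\operatorname{diam}\Omega)^{-2}I$, and Khan-Saha-Tuerkoen \cite{KST} obtained a priori estimates in several geometries. Sz\'ekelyhidi-Weinkove \cite{SW} proved weak Harnack inequalities for the eigenvalues of the Hessian of convex solutions, under the structure condition of \cite{BG} and with constants depending on the solution. Theorem \ref{weak} gives the correct order of magnitude in all $n$ directions at once, uniformly in the domain.

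The auxiliary function is treated in section 2. Section 3 contains a splitting lemma for limits of ground states, a gradient estimate, and the proof of Theorem \ref{weak}. Theorem \ref{counter} and Corollary \ref{linear} are proved in section 4, and Theorem \ref{concave} in section 5.

\section{An auxiliary function}

After adding a constant to $V$ and $\lambda$, we may assume $V\ge0$. The function $v$ is smooth and convex in $\Omega$, and it tends to $+\infty$ at $\partial\Omega$. Set
\[
W=\nabla^2v,\qquad\cL=\Delta-2\nabla v\cdot\nabla.
\]
Equation \eqref{eq} reads $\Delta v=|\nabla v|^2+\lambda-V$. Therefore
\begin{equation}\label{LW}
\cL v\le\lambda,\qquad\cL W=2W^2-\nabla^2V.
\end{equation}

Let $T_t=e^{t(\Delta-V+\lambda)}$ be the Dirichlet semigroup. We extend $u$ and the kernel of $T_t$ by zero, so that $T_t$ is a self-adjoint contraction of $L^2(\R^n)$. Its kernel is log-concave on $\R^n\times\R^n$ by \cite{BL}. Marginals of log-concave functions are log-concave by Pr\'ekopa's theorem \cite{P}. Hence, for every log-concave $F\in L^2(\R^n)$,
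\begin{equation}\label{LC}
T_tF\quad\text{and}\quad b\mapsto\int F(\cdot-b)\,T_t[F(\cdot-b)]\quad\text{are log-concave on }\R^n.
\end{equation}

Put $P_tf=u^{-1}T_t(uf)$. This is a Markov semigroup, symmetric with respect to $d\mu=u^2dx$. Its Dirichlet form is $\cE(f)=\int|\nabla f|^2d\mu$, and the domain of $\cE$ contains all Lipschitz functions. If $f\in C^\infty(\overline\Omega)$, then $P_tf$ is a bounded smooth solution of $\partial_tg=\cL g$ on $\Omega\times[0,\infty)$. The spectral theorem gives
\begin{equation}\label{spec}
\max\big\{\|f-P_tf\|_\mu^2,\ t\cE(P_tf)\big\}\le\int f(f-P_tf)\,d\mu\le\min\big\{\|f\|_\mu^2,\ t\cE(f)\big\},
\end{equation}
where $\|\cdot\|_\mu$ is the norm of $L^2(\mu)$.

The next proposition is our quantitative microscopic convexity principle.

\begin{proposition}\label{micro}
Let $f$ be an affine function with gradient $\xi$. Then
\begin{equation}\label{key}
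|e\cdot\nabla(P_tf-f)|^2\le2t|\xi|^2v_{ee}\quad\text{in }\Omega,\qquad\forall t>0,\ e\in\R^n.
\end{equation}
\end{proposition}

We need two lemmas first. The estimates in the second one are standard in the Bakry-\'Emery theory \cite{BGL}. We prove them here because $\cL$ is singular at the boundary.

\begin{lemma}\label{mp}
Suppose $\phi$ is smooth and bounded above on $\Omega\times[0,T]$, $(\partial_t-\cL)\phi\le0$, and $\phi(\cdot,0)\le0$. Then $\phi\le0$.
\end{lemma}

\noindent\textbf{Proof.} Otherwise, for small $\delta>0$, the function $\psi=\phi-\delta(v+(\lambda+1)t)$ attains a positive maximum at a point of $\Omega\times(0,T]$. This is impossible, since $(\partial_t-\cL)\psi\le-\delta$ by \eqref{LW}. \qed

\begin{lemma}\label{grad}
Let $f$ be affine with gradient $\xi$. There is an absolute constant $C$ such that
\[
|\nabla P_tf|\le|\xi|,\qquad|\nabla P_tf|\le Ct^{-1/2}P_t|f|.
\]
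\end{lemma}

\noindent\textbf{Proof.} Let $g=P_tf$. On $\Omega\times\Omega\times[0,T]$ consider
\begin{align*}
\psi&=g(x,t)-g(\tilde x,t)-|\xi||x-\tilde x|-\delta\big(v(x)+v(\tilde x)+(2\lambda+1)t\big),\\
\tilde\cL&=\sum_i(\partial_{x_i}+\partial_{\tilde x_i})^2-2\nabla v(x)\cdot\nabla_x-2\nabla v(\tilde x)\cdot\nabla_{\tilde x}.
\end{align*}
A positive supremum of $\psi$ would be attained with $t>0$ and $x\ne\tilde x$. At such a point $\tilde\cL|x-\tilde x|\le0$ by the convexity of $v$, so $(\partial_t-\tilde\cL)\psi\le-\delta$, which is impossible. Letting $\delta\to0$ gives the first estimate.

Differentiating the equation for $g$, we get
\begin{equation}\label{dg}
(\partial_t-\cL)\nabla g=-2W\nabla g.
\end{equation}
Hence the bounded function $\phi=g^2+2t|\nabla g|^2-P_t(f^2)$ satisfies
\[
(\partial_t-\cL)\phi=-4t|\nabla^2g|^2-8tW(\nabla g,\nabla g)\le0.
\]
By Lemma \ref{mp}, $2t|\nabla g|^2\le P_t(f^2)$. The transition probabilities of $P_t$ are log-concave. For a log-concave probability measure, the $L^2$ norm of an affine function is at most an absolute constant times its $L^1$ norm (Borell \cite{Bo}). The second estimate follows. \qed

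\medskip

\noindent\textbf{Proof of Proposition \ref{micro}.} Let $Y=\nabla P_tf-\xi$ and $W_\epsilon=W+\epsilon I$ with $\epsilon>0$. The auxiliary function is
\[
q=-\frac{\det\begin{pmatrix}0&Y^T\\Y&W_\epsilon\end{pmatrix}}{\det W_\epsilon}=Y^TW_\epsilon^{-1}Y.
\]
It vanishes at $t=0$, and $q\le4|\xi|^2/\epsilon$ by Lemma \ref{grad}. Put $z=W_\epsilon^{-1}Y$. Denoting $\partial_{x_\alpha}$ by a subscript, we have $W_\epsilon z_\alpha=Y_\alpha-W_\alpha z$, and so
\begin{align*}
q_\alpha&=2z\cdot Y_\alpha-W_\alpha(z,z),\\
q_{\alpha\alpha}&=2z\cdot Y_{\alpha\alpha}-W_{\alpha\alpha}(z,z)+2W_\epsilon(z_\alpha,z_\alpha).
\end{align*}
The last term is nonnegative, and it collects the third derivatives of $v$ produced by the quotient. By \eqref{LW}, \eqref{dg} and $Y=Wz+\epsilon z$,
\begin{align*}
(\partial_t-\cL)q&=-4Wz\cdot(Y+\xi)+2|Wz|^2-\nabla^2V(z,z)-2\sum_\alpha W_\epsilon(z_\alpha,z_\alpha)\\
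&\le-2|Wz|^2-4Wz\cdot\xi\ \le\ 2|\xi|^2.
\end{align*}
Lemma \ref{mp} yields $q\le2t|\xi|^2$. Since $(e\cdot Y)^2\le q\,W_\epsilon(e,e)$, we obtain \eqref{key} as $\epsilon\to0$. \qed

\begin{remark}
Proposition \ref{micro} contains the classical conclusion $W>0$. If $v_{ee}(x)=0$, then $e\cdot\nabla P_tf(x)=e\cdot\xi$ for all $t$ and $\xi$. The left side tends to $0$ as $t\to\infty$ by Lemma \ref{grad}, so $e=0$.
\end{remark}

\section{A weak Harnack inequality}

In this section we work in the normalized variables $y_i=x_i/L_i$. We write $\partial_i=\partial/\partial y_i$ and $D=(\partial_1,\dots,\partial_n)$, and we rescale $\mu$ to $d\mu=u^2dy$. Then \eqref{LC} and \eqref{spec} remain valid, with
\[
\cE(f)=\sum_iL_i^{-2}\int(\partial_if)^2d\mu.
\]
Let $y_*$ be the maximum point of $u$. By \eqref{john} and convexity, $|y-y_*|\le2n\max\{1,v(y)\}$. Hence
\begin{equation}\label{tails}
u\ge e^{-1}\ \text{ on the unit ball }B_1,\qquad u(y)\le e^{1-|y|/(3n)}\ \text{ on }\R^n.
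\end{equation}
Suppose $f=a\cdot y+\text{const}$, where $|a|\le1$ and $a_l=0$ for $l<j$. Its gradient in the original variables has length at most $1/L_j$. For $t=\tau L_j^2$, Proposition \ref{micro} and Lemma \ref{grad} become
\begin{equation}\label{norm}
|e\cdot D(P_tf-f)|^2\le2\tau D^2v(e,e),\qquad|\partial_lP_tf|\le\frac{CL_l}{L_j\sqrt\tau}P_t|f|.
\end{equation}

The main step towards Theorem \ref{weak} is a gradient estimate. It does not follow from log-concavity alone, which would allow $u$ to be close to the indicator function of a convex set.

\begin{proposition}\label{lip}
There is $C=C(n,h)$ such that $|Dv|\le C$ on $K_h$. Consequently, there is $\delta=\delta(n,h)>0$ such that $B_\delta(y)\subset K_{h+1}$ for all $y\in K_h$.
\end{proposition}

We argue by compactness. Consider any sequence of problems \eqref{eq} in $\R^n$, each written in its own normalized variables, with ground states $u_k=e^{-v_k}$. We omit the index $k$ from $L_i$, $T_t$, $P_t$, $\mu$ and $\cE$. By \eqref{tails} and the selection theorem for convex functions, a subsequence converges almost everywhere and in $L^2(\R^n)$ to a log-concave function $u_\infty=e^{-v_\infty}$. Let $U$ be the interior of its support, and put $u_\infty=0$ outside $U$. Then $v_k\to v_\infty$ locally uniformly in $U$.

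We may also assume that each ratio $L_i/L_{i+1}$ converges. Call $j$ a \emph{leading index} if $j=1$ or $L_{j-1}/L_j\to0$. The \emph{block} of $j$ is the set of $i\ge j$ for which $L_i/L_j$ stays bounded. The blocks partition $\{1,\dots,n\}$. Given a leading index $j$, we write
\[
y'=(y_1,\dots,y_{j-1}),\qquad y''=(y_j,\dots,y_n),\qquad\bar u(y'')=\Big(\int u_\infty^2\,dy'\Big)^{1/2}.
\]
The function $\bar u=e^{-\bar v}$ is bounded and log-concave, and it is positive on the projection $U''$ of $U$. If $j=1$, there is no variable $y'$, and $\bar u=u_\infty$.

\begin{lemma}\label{split}
For each leading index $j$ there are a matrix $B$ and a bounded log-concave function $\varphi_0$, with $\int\varphi_0^2\,dy'=1$, such that
\[
u_\infty(y)=\varphi_0(y'-By'')\,\bar u(y'').
\]
\end{lemma}

\noindent\textbf{Proof.} For $j=1$ we take $\varphi_0=1$. Let $j>1$, and set $\varphi=u_\infty/\bar u$ on $U$ and $\varphi=0$ elsewhere. Choose the times $t_k=L_{j-1}L_j$.

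For $F\in C_c(U)$ and large $k$, the functions $g_k=P_{t_k}(F/u_k)$, extended by zero, are uniformly bounded. Let $g$ be a weak$^*$ limit of a subsequence. By \eqref{spec},
\[
\sum_{l<j}\int(\partial_lg_k)^2d\mu\le\frac{L_{j-1}^2}{t_k}\int F^2dy\to0.
\]
The slices of $U$ are convex, so $g$ depends only on $y''$ in $U$. Let $\zeta=\zeta(y'')$ be smooth with compact support. Then \eqref{spec} gives $\|\zeta-P_{t_k}\zeta\|_\mu^2\le Ct_k/L_j^2\to0$. By the symmetry of $P_{t_k}$, we find $\int g\zeta u_\infty^2\,dy=\int F\zeta u_\infty\,dy$. Thus $g\bar u=\int F\varphi\,dy'$. This determines $g$ in $U$, so along the whole sequence
\begin{equation}\label{proj}
\int F\,T_{t_k}F\,dy=\int Fu_kg_k\,dy\ \to\ \int\Big(\int F\varphi\,dy'\Big)^2dy''.
\end{equation}

Take $F=(1-|y-b|/r)_+$. By \eqref{LC}, the right side of \eqref{proj} is log-concave in $b$ on the convex set $\{b:\overline{B_r(b)}\subset U\}$. Dividing it by $\int(\int F\,dy')^2dy''$ and letting $r\to0$, we see that $\varphi^2$ is log-concave. On the other hand, $\int\varphi^2dy'=1$ for every $y''\in U''$.

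We now use the equality case of the Pr\'ekopa-Leindler inequality, due to Dubuc \cite{D}: if probability densities satisfy $f_0(\frac{p+\tilde p}2)^2\ge f_1(p)f_2(\tilde p)$ for all $p,\tilde p$, then $f_1=f_0(\cdot+b)$ and $f_2=f_0(\cdot-b)$ almost everywhere, for some vector $b$. It shows that the slices $\varphi^2(\cdot,y'')$ are translates of one another. It also shows that their barycenter is a midpoint affine function of $y''$. Being measurable, this function is affine, and the lemma follows. \qed

\medskip

\noindent\textbf{Proof of Proposition \ref{lip}.} We may assume $h\ge1$. If the estimate fails, there is a sequence as above, with points $y^k\to y^0$ such that
\[
v_k(y^k)\le h,\qquad|Dv_k(y^k)|\to\infty,\qquad-\frac{Dv_k(y^k)}{|Dv_k(y^k)|}\to a.
\]
Let $f(y)=a\cdot(y-y^0)$. By convexity $u_k\to0$ on $\{f<0\}$, so $\int f_-\,d\mu\to0$ by \eqref{tails}. Convexity also gives $v_\infty\le h$ in the interior of the convex hull of $y^0$ and $B_1$. Let $i$ be the first index with $a_i\ne0$, and let $j$ be the leading index of its block. Then $f$ depends only on $y''$.

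\medskip

\emph{Step 1.} Fix $\tau>0$, and set $t=\tau L_j^2$ and $w_k=P_tf-f$. Integrating the first inequality of \eqref{norm} along a segment, we get
\begin{equation}\label{osc}
|w_k(y)-w_k(\tilde y)|^2\le2\tau\,(Dv_k(y)-Dv_k(\tilde y))\cdot(y-\tilde y).
\end{equation}
Also $\|w_k\|_\mu^2\le C\tau$ by \eqref{spec}. So a subsequence converges locally uniformly in $U$ to a function $w^\tau$.

We have $P_t|f|=f+w_k+2P_tf_-$. The last term tends to $0$ in $L^1_{\rm loc}(U)$, because $\mu$ is invariant. Hence the second inequality of \eqref{norm} shows that $w^\tau$ depends only on $y''$. It also gives
\begin{equation}\label{loglip}
|\partial_i(f+w^\tau)|\le C_1\tau^{-1/2}(f+w^\tau)
\end{equation}
in the sense of distributions on $U$, with $C_1$ independent of $\tau$.

For $\chi\in C_c^\infty(U'')$, the first estimate of Lemma \ref{grad} yields
\[
\Big|\int\chi w_k\,d\mu\Big|=\Big|\int_0^t\cE(\chi,P_sf)\,ds\Big|\le\tau\int|D\chi|\,d\mu.
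\]
Since $\|w_k\|_\mu$ is bounded and $u_k\to u_\infty$ in $L^2$, we may pass to the limit:
\begin{equation}\label{mean}
\Big|\int\chi w^\tau\bar u^2dy''\Big|\le\tau\int|D\chi|\,\bar u^2dy''.
\end{equation}

\emph{Step 2.} We now let $\tau\to0$. Let $\Gamma$ be the open convex cone generated by $B_1-y^0$, and let $\Gamma''$ be its projection. A convex function has the same limit at a boundary point along all segments coming from the interior of its domain \cite[Theorem 7.5]{R}. For $v_\infty$ at $y^0$ this limit lies in $[0,h]$. Thus the convex functions $z\mapsto v_\infty(y^0+\sqrt\tau z)$ converge to a constant, pointwise and hence locally uniformly in $\Gamma$. By Lemma \ref{split}, $\bar u\ge u_\infty/\sup\varphi_0$. So, in the same way, $\bar u((y^0)''+\sqrt\tau z'')$ converges to a positive constant, locally uniformly in $\Gamma''$.

Set $\tilde w^\tau(z)=\tau^{-1/2}w^\tau(y^0+\sqrt\tau z)$. The gradient of a convex function on a compact set is controlled by its oscillation on a neighborhood. Therefore \eqref{osc} shows that the oscillation of $\tilde w^\tau$ on each compact subset of $\Gamma$ tends to $0$. That is, $\tilde w^\tau=b_\tau+o(1)$ locally uniformly, for some constants $b_\tau$.

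Fix a nonzero $\chi_0\ge0$ in $C_c^\infty(\Gamma'')$. Apply \eqref{mean} to $\chi=\chi_0\big((y''-(y^0)'')/(R\sqrt\tau)\big)$, where $R>0$ is fixed. We obtain
\[
\limsup_{\tau\to0}|b_\tau|\le\frac{\int|D\chi_0|}{R\int\chi_0}.
\]
As $R$ is arbitrary, $\tilde w^\tau\to0$ locally uniformly in $\Gamma$.

Inequality \eqref{loglip} reads $|\partial_{z_i}(a\cdot z+\tilde w^\tau)|\le C_1(a\cdot z+\tilde w^\tau)$. In the limit, $|a_i|\le C_1\,a\cdot z$ for all $z\in\Gamma$. Letting $z\to0$ gives $a_i=0$, a contradiction.

The last assertion of the proposition follows from the gradient bound on $K_{h+1}$. \qed

\medskip

The second inequality of \eqref{norm} is of no use when $L_l$ is much larger than $L_j$. The next lemma covers these directions.

\begin{lemma}\label{long}
There is $C=C(n,h)$ such that $P_t|y_j|+|DP_ty_j|\le C$ on $K_h$, for all $t>0$ and all $j$.
\end{lemma}

\noindent\textbf{Proof.} The function $\sigma(s)=\log(1+e^s)$ is log-concave, since $\sigma\sigma''\le(\sigma')^2$ amounts to $\log(1+e^s)\le e^s$. It satisfies
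\[
s=\sigma(s)-\sigma(-s),\qquad\sigma(s)+|\log\sigma(s)|\le2(1+|s|).
\]
So it suffices to bound $P_tg$ and $DP_tg$ for $g=\sigma(\pm y_j)$. By Jensen's inequality, $P_t\log g\le\log P_tg\le P_tg$. Hence, by \eqref{tails},
\[
\int|\log P_tg|\,d\mu\le\int(g+|\log g|)\,d\mu\le C(n).
\]
By \eqref{LC}, the function $\psi=v-\log P_tg=-\log T_t(ug)$ is convex. Let $y\in K_h$. Since $B_\delta(y)\subset K_{h+1}$, we have $\int_{B_\delta(y)}|\psi|\le C(n,h)$. The $L^1$ norm of a convex function on a ball controls its value and its gradient at the center. Together with Proposition \ref{lip}, this bounds $\log P_tg$ and $D\log P_tg$ at $y$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{weak}.} In the normalized variables, the norm in \eqref{john} is the Euclidean norm. By \eqref{norm} and Lemma \ref{long}, there is $C_0=C_0(n,h)$ such that on $K_h$, for $t=\tau L_j^2$,
\[
|\partial_lP_ty_j|\le C_0\tau^{-1/2}\quad(l\le j),\qquad|\partial_lP_ty_j|\le C_0\quad(l>j).
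\]
Set $R=1+4C_0$ and $\sqrt\tau=4C_0nR^n$. Given a vector $e=(e_1,\dots,e_n)$, choose $j$ so that $R^j|e_j|$ is maximal. Then
\[
\sum_{l>j}|e_l|\le\frac{|e_j|}{4C_0},\qquad\sum_{l=1}^n|e_l|\le nR^n|e_j|.
\]
It follows that $|e\cdot DP_ty_j|\le\frac12|e_j|$. The first inequality of \eqref{norm}, with $f=y_j$, now gives
\[
2\tau D^2v(e,e)\ge\frac{e_j^2}4\ge\frac{|e|^2}{4n^2R^{2n}}\quad\text{on }K_h.
\]
This is the lower bound.

For the upper bound, note that $D^2v(e,e)\le|e|^2\Delta_yv$. By \eqref{tails} the convex set $K_h$ lies in a ball of radius $3n(1+h)$, so its perimeter is bounded. The divergence theorem and Proposition \ref{lip} give $\int_{K_h}\Delta_yv\,dy\le C(n,h)$. Finally, $|K_h|\ge\min\{h,1\}^n|B_1|$ by convexity. \qed

\section{Inequality \eqref{harnack} and counterexamples}

In this section $V=0$, and we return to the original variables. Our domains are thin, with a very slight ridge above the maximum point. The ridge occupies a small part of the region where $u$ lives. It therefore has little effect on the eigenvalues of the cross sections, which determine the length of $K_1$, while it is fully felt by the Hessian at the maximum point.

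To turn eigenvalue estimates into estimates of level sets, we use the following lemma.

\begin{lemma}\label{heis}
Let $\phi\in H^1(\R^d)\cap C_c(\R^d)$ be log-concave and even in each variable, with $\phi(0)=1$. If $\int\phi_{x_i}^2\le\ell^{-2}\int\phi^2$, then $\phi\ge e^{-1}$ on the segment $|x_i|\le c(d)\ell$ of the $x_i$-axis.
\end{lemma}

\noindent\textbf{Proof.} Let $K=\{\phi\ge e^{-1}\}$, let $|\cdot|_K$ be its gauge, and let $T=\max_Kx_i$. By symmetry and convexity, $K$ contains the segment $|x_i|\le T$ of the axis. Since $\phi\le e^{1-|x|_K}$ and $|x_i|\le T|x|_K$, we have $\int x_i^2\phi^2\le CT^2|K|\le CT^2\int\phi^2$. Hence
\[
\int\phi^2=-2\int x_i\phi\,\phi_{x_i}\le CT\ell^{-1}\int\phi^2,
\]
and $T\ge c\ell$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{counter}.} Write $x=(r,z,s)\in\R\times\R^{n-2}\times\R$ and $|z|_\infty=\max_i|z_i|$. For large $L$, set $N=L^{(n+1)/2}$ and
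\[
\Omega=\Big\{|r|+L^{-3}\max\Big(|z|_\infty,\,1+\frac{|s|}N\Big)<1,\quad|s|<N\Big\}.
\]
This is a convex polytope with the required symmetries. So $u$ is even in each variable, and $x_*=0$. Since $L^3\le N$, the ratio $\kappa(\Omega)$ is comparable to $N$. For $a=1,2$ let
\[
\omega_a=\{(r,z):|r|<H_a(z)\},\qquad H_a(z)=1-L^{-3}\max(|z|_\infty,a),
\]
and let $\lambda(\omega_a)$ be the first Dirichlet eigenvalue of $\omega_a$. Then
\begin{equation}\label{incl}
\omega_2\times(-N,N)\subset\Omega\subset\omega_1\times(-N,N).
\end{equation}
The positive constants $c,C$ below depend only on $n$.

\medskip

\emph{Step 1: $\lambda(\omega_2)\le\lambda(\omega_1)+CN^{-2}$.} Let $\phi$ be the ground state of $\omega_1$, with $\phi(0)=\max\phi=1$. The domain $\omega_1$ contains the box $\{|r|<1-L^{-2},\ |z|_\infty<L\}$, so
\[
\lambda(\omega_1)\le\frac{\pi^2}4+CL^{-2}.
\]
It lies in $\{|r|<1\}$, so $\int\phi_r^2\ge\frac{\pi^2}4\int\phi^2$. Consequently
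\[
\int|\nabla_z\phi|^2\le CL^{-2}\int\phi^2,\qquad\int\phi_r^2\le C\int\phi^2.
\]
By Lemma \ref{heis} and the convexity of $\{\phi\ge e^{-1}\}$,
\begin{equation}\label{mass}
\int\phi^2\ge cL^{n-2}.
\end{equation}

Let $\theta=H_1/H_2$. Then $\theta=1$ for $|z|_\infty\ge2$, and $|\theta-1|+|\nabla\theta|\le CL^{-3}$. The function $\tilde\phi(r,z)=\phi(\theta(z)r,z)$ belongs to $H^1_0(\omega_2)$. Passing from $\phi$ to $\tilde\phi$ changes the numerator and the denominator of the Rayleigh quotient by at most
\[
CL^{-3}\int_{|z|_\infty<2}(|\nabla\phi|^2+\phi^2)\le CL^{-3}.
\]
Here we used $\phi\le1$ and Caccioppoli's inequality with a cutoff in $z$. By \eqref{mass}, the quotient changes by at most $CL^{-3}L^{2-n}=CN^{-2}$.

\medskip

\emph{Step 2: the level sets are long.} By the first inclusion in \eqref{incl} and Step 1,
\[
\lambda\le\lambda(\omega_2)+\frac{\pi^2}{4N^2}\le\lambda(\omega_1)+CN^{-2}.
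\]
In particular $\lambda\le C$. By the second inclusion, $\int(u_r^2+|\nabla_zu|^2)\ge\lambda(\omega_1)\int u^2$. Thus $\int u_s^2\le CN^{-2}\int u^2$, and Lemma \ref{heis} gives $v(0,0,c_1N)\le1$ with $c_1=c_1(n)>0$.

For $0<h\le1$, convexity shows that the segment $0\le s\le c_1hN$ of the $s$-axis lies in $K_h$. Since $v(0)=v_s(0)=0$, Taylor's formula on this segment yields
\begin{equation}\label{small}
\inf_{K_h}v_{ss}\le\frac2{c_1^2hN^2}.
\end{equation}

\emph{Step 3: the Hessian at the origin is large.} Let $\beta=L^{-3}N^{-1}$. Over the set $\{|z|_\infty<1,\ 0<s<1\}$, the upper boundary of $\Omega$ is the flat piece
\[
r=1-L^{-3}-\beta s,
\]
and $u$ is smooth up to it. Let $\Sigma$ be the part of this piece where $|z|_\infty\le\frac12$ and $\frac14\le s\le\frac34$.

For large $L$, the domain $\Omega$ contains the box $Q=\{|r|<0.99,\ |z|_\infty<2,\ |s|<2\}$. Since $u(0)=1$ and $\lambda\le C$, the classical Harnack inequality gives $u\ge c$ on $\{|r|\le0.95,\ |z|_\infty\le1,\ |s|\le1\}$. At each point of $\Sigma$ there is an interior tangent ball of radius $\frac18$, and the concentric ball of radius $\frac1{16}$ lies in this last set. As $u$ is superharmonic, the Hopf barrier gives $|\nabla u|\ge c$ on $\Sigma$.

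Now let $w=-u_s$. It solves $\Delta w+\lambda w=0$ and vanishes for $s=0$. Since $u$ is even and log-concave in $s$, we have $w\ge0$ in $\Omega\cap\{s>0\}$, so $w$ is superharmonic there. Differentiating $u=0$ along $\Sigma$, we get $u_s=\beta u_r$. Hence
\[
w\ge c\beta\quad\text{on }\Sigma.
\]
Let $p\in\Sigma$ be the point with $z=0$ and $s=\frac12$. In the half ball $B_{1/8}(p)\cap\Omega$, compare $w$ with the harmonic measure of the flat face. This gives $w\ge c\beta$ at the point at distance $\frac1{16}$ from $p$ along the inner normal. Harnack's inequality in $Q\cap\{s>0\}$ then gives $w\ge c\beta$ on the ball of radius $\frac14$ centered at $(0,0,\frac12)$. The concentric ball of radius $\frac12$ is tangent to $\{s=0\}$ at the origin. The Hopf barrier in this ball yields
\begin{equation}\label{large}
v_{ss}(0)=-u_{ss}(0)=w_s(0)\ge c\beta.
\end{equation}

Since $\beta N^2=NL^{-3}=N^{\frac{n-5}{n+1}}$, the inequality in the theorem follows from \eqref{small} and \eqref{large}. It rules out a uniform constant in \eqref{harnack} for $h\le1$, and hence for all larger $h$. \qed

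\begin{remark}
The corners play no role. Each of these polytopes can be exhausted by smooth, uniformly convex domains with the same symmetries. Their ground states converge in $C^2_{\rm loc}(\Omega)$, so \eqref{harnack} fails for such domains as well. The set where it fails is necessarily small. By Theorem \ref{weak} and Chebyshev's inequality applied to $\Delta_yv$, inequality \eqref{harnack} holds with constant $C(n,h)/\epsilon$ once a set of measure at most $\epsilon|K_h|$ is removed from $K_h$.
\end{remark}

\noindent\textbf{Proof of Corollary \ref{linear}.} We use the coordinates in \eqref{john}. Since $\Omega$ contains a ball of radius $L_1$, we have $\lambda\le CL_1^{-2}$. Let $x\in K_h$. By Proposition \ref{lip}, the Euclidean ball of radius $\delta L_1$ about $x$ lies in $K_{h+1}$, and $|u_{x_i}|\le C/L_i$ there. The interior gradient estimate for the equation $(\Delta+\lambda)u_{x_i}=0$ gives $|u_{x_ix_i}(x)|\le C/(L_1L_i)$. Hence
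\[
v_{x_ix_i}=-\frac{u_{x_ix_i}}u+v_{x_i}^2\le\frac C{L_1L_i}\quad\text{on }K_h.
\]
By convexity, $v_{ee}\le C(L_n/L_1)\|e\|^2$ on $K_h$. By \eqref{tails},
\[
\int u^2=-2\int x_1uu_{x_1}\le CL_1\sqrt\lambda\int u^2.
\]
So $L_1\ge c\lambda^{-1/2}$, which is at least a constant times the inradius of $\Omega$. As $L_n\le\operatorname{diam}\Omega$, we have $L_n/L_1\le C\kappa(\Omega)$. The lower bound in Theorem \ref{weak} completes the proof. \qed

\section{Geometric applications}

We again allow any convex $V$, and we use the normalized variables. Since
\begin{equation}\label{D2u}
-D^2u=u\,(D^2v-Dv\otimes Dv),
\end{equation}
Theorem \ref{concave} will follow from Theorem \ref{weak} once $Dv$ is known to be uniformly small near $y_*$. By Theorem \ref{counter}, there is in general no uniform Lipschitz bound for $Dv$. The following weaker statement is true, and it is enough.

\begin{proposition}\label{equi}
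For $h,\epsilon>0$ there is $\rho=\rho(n,h,\epsilon)>0$ such that $|Dv(y)-Dv(\tilde y)|\le\epsilon$ whenever $y,\tilde y\in K_h$ and $|y-\tilde y|\le\rho$.
\end{proposition}

It rests on the regularity of the limits considered in section 3.

\begin{lemma}\label{diff}
Every such limit $v_\infty$ is differentiable in $U$.
\end{lemma}

\noindent\textbf{Proof.} Fix a leading index $j$ with block $I$, and use the notation of Lemma \ref{split}. For $i\in I$ let $c_i=\lim L_j^2/L_i^2>0$. Let $\eta(y'')$ be a smooth log-concave function supported in a small ball about $0$, with $\int\eta^2=1$. Let $b$ range over the convex set of those vectors for which $\eta_b=\eta(\cdot-b)$ has its support in $U''$. Put
\[
\zeta_b=\frac{\eta_b}{\bar u},\qquad F_b=u_\infty\zeta_b=\varphi_0(y'-By'')\,\eta(y''-b).
\]
The function $\zeta_b$ is bounded and Lipschitz. The function $F_b$ has norm $1$ in $L^2$, and it is the translate of a fixed log-concave function by the vector $(Bb,b)$.

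Choose $\tau_k\to0$ so slowly that $\|u_k-u_\infty\|_{L^2}=o(\tau_k)$, and let $t_k=\tau_kL_j^2$. By \eqref{LC}, the function $m_k(b)=\int F_b\,T_{t_k}F_b\,dy$ is log-concave. Replacing $F_b$ by $u_k\zeta_b$, we find
\begin{equation}\label{mk}
1-m_k(b)=\int\zeta_b(\zeta_b-P_{t_k}\zeta_b)\,d\mu+o(\tau_k).
\end{equation}
Since $\zeta_b$ depends only on $y''$,
\[
L_j^2\,\cE(\zeta_b)\to E(b):=\sum_{i\in I}c_i\int(\partial_i\zeta_b)^2\bar u^2dy''.
\]
By \eqref{spec}, $P_{t_k}\zeta_b\to\zeta_b$ in $L^2_{\rm loc}(U)$. Weak lower semicontinuity on compact subsets of $U$ then gives $\liminf L_j^2\,\cE(P_{t_k}\zeta_b)\ge E(b)$. Again by \eqref{spec}, the integral in \eqref{mk} lies between $t_k\cE(P_{t_k}\zeta_b)$ and $t_k\cE(\zeta_b)$. We conclude that
\[
E(b)=\lim_{k\to\infty}\frac{-\log m_k(b)}{\tau_k}.
\]
So $E$ is convex. On the other hand,
\[
E(b)=\sum_{i\in I}c_i\int(\partial_i\eta_b+\eta_b\,\partial_i\bar v)^2dy''=\sum_{i\in I}c_i\int(\partial_i\eta)^2dy''+\langle\Phi,\eta_b^2\rangle,
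\]
where $\Phi$ is the distribution $\sum_{i\in I}c_i\big((\partial_i\bar v)^2-\partial_i^2\bar v\big)$ on $U''$. Letting the support of $\eta$ shrink, we see that $\Phi$ is a limit of convex functions in the sense of distributions. Hence it is a convex function, and in particular it is locally bounded.

Each $\partial_i^2\bar v$ is a nonnegative measure, and $\bar v$ is locally Lipschitz. It follows that $\partial_i^2\bar v\in L^\infty_{\rm loc}(U'')$ for $i\in I$. By mollification, $\bar v$ is locally $C^{1,1}$ on every line parallel to the $i$-th coordinate vector $\mathbf e_i$. By Lemma \ref{split}, $v_\infty$ then has a two-sided derivative in the direction $(B\mathbf e_i,\mathbf e_i)$ at every point of $U$.

As $I$ runs over all blocks, these directions form a triangular basis of $\R^n$. A convex function with two-sided derivatives along a basis is differentiable \cite[Theorem 25.2]{R}. \qed

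\medskip

\noindent\textbf{Proof of Proposition \ref{equi}.} Suppose not. Then there is a sequence of problems, with points $y^k,\tilde y^k\in\{v_k\le h\}$ converging to the same point $y^0$, such that $|Dv_k(y^k)-Dv_k(\tilde y^k)|>\epsilon$. Pass to a limit as in section 3. By Proposition \ref{lip}, $v_k\le h+1$ on $B_{\delta/2}(y^0)$ for large $k$, so $y^0\in U$. When differentiable convex functions converge to a differentiable function, their gradients converge locally uniformly to its gradient, which is continuous \cite[Theorems 25.5 and 25.7]{R}. In view of Lemma \ref{diff}, this is a contradiction. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{concave}.} By Theorem \ref{weak}, $D^2v\ge c_0I$ on $K_1$ with $c_0=c_0(n)>0$. Hence $v(y)\ge\frac{c_0}2|y-y_*|^2$ on $K_1$. Take $\rho$ from Proposition \ref{equi} with $h=1$ and $\epsilon^2=c_0/2$, and set $h_0=\min\{1,c_0\rho^2/2\}$. On $K_{h_0}$ we have $|y-y_*|\le\rho$, and so $|Dv|^2\le c_0/2$. By \eqref{D2u}, $-D^2u\ge\frac12e^{-1}c_0I$ on $K_{h_0}$. \qed

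\begin{remark}
The second fundamental form of $\partial K_h$ in the normalized variables is the restriction of $D^2v/|Dv|$ to the tangent space. By Theorem \ref{weak} and Proposition \ref{lip}, all its principal curvatures are at least $c(n,h)>0$. Thus, after the affine normalization \eqref{john}, the level sets of the ground state are uniformly convex, whatever the domain and the convex potential.
\end{remark}

\end{document}
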